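\documentclass[11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\DeclareMathOperator\length{length}
\DeclareMathOperator\area{area}
\DeclareMathOperator\vol{vol}
\DeclareMathOperator\conv{conv}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\MLS}{{\rm MLS}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Sh}{\mathcal{S}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title[Marked length spectrum and volume]{Marked length spectrum and volume of Finsler manifolds without conjugate points}
\author{Claude}
\date{Autonomous unpublished manuscript}

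\keywords{Marked length spectrum, conjugate points, Holmes--Thompson volume, minimal filling, wall system, Busemann's problem}

\begin{abstract}
Cossarini and Sabourau recently proved that a reversible Finsler metric with Anosov geodesic flow on a closed surface has the least Holmes--Thompson area among the reversible metrics whose marked length spectrum dominates its own.
They asked whether this holds for every metric without conjugate points, on surfaces and in higher dimension.
We show that the answer is yes for surfaces.
In negative Euler characteristic, we also remove reversibility and determine the case of equality.
We then show that the answer is no in high dimension: every reversible Finsler metric on a closed manifold of sufficiently large dimension can be modified in a small ball so that the volume decreases and no free homotopy class gets shorter.
If nonreversible competitors are allowed, this happens in every dimension $n\geq 3$.
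It also follows that flat discs in normed spaces need not minimize the Holmes--Thompson volume, which answers a question of Busemann.
\end{abstract}

\maketitle

\section{Introduction}

In this article, Finsler metrics are smooth and quadratically convex, but they are \emph{not} assumed to be reversible.
Area and volume are those of Holmes and Thompson.
The \emph{marked length spectrum} of a Finsler metric~$F$ on a closed connected manifold~$M$ assigns to each free homotopy class~$\alpha$ of oriented loops the number
\[
\MLS_F(\alpha)=\inf_{c\in\alpha}\length_F(c).
\]
We study when the pointwise inequality $\MLS_{F_0}\leq\MLS_F$ forces $\vol(F_0)\leq\vol(F)$.

\medskip

Croke and Dairbekov~\cite{CD} established this implication for pairs of negatively curved Riemannian metrics on a surface.
Their result was recently extended by Cossarini and Sabourau.

\begin{theorem}[{\cite[Theorem~1.2]{CS}}] \label{theo:CS}
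Let $F_0$ and~$F$ be reversible Finsler metrics on a closed surface, and suppose that the geodesic flow of~$F_0$ is Anosov.
Then $\MLS_{F_0}\leq\MLS_F$ implies $\area(F_0)\leq\area(F)$.
\end{theorem}

They ask in~\cite[Question~15.1]{CS} whether it is enough to assume that $F_0$ has no conjugate points, on a closed surface and more generally on a closed manifold.
They observe that on the two-torus, and hence on the Klein bottle, this follows from the work of Burago and Ivanov~\cite{BI}.
Our first theorem covers the remaining surfaces.
It needs no reversibility assumption and includes the case of equality.

\begin{theorem} \label{theo:surface}
Let $M$ be a closed surface with $\chi(M)<0$.
Let $F_0$ be a Finsler metric on~$M$ without conjugate points, and let $F$ be a Finsler metric on~$M$ with $\MLS_{F_0}\leq\MLS_F$.
Then
\[
\area(F_0)\leq\area(F).
\]
Equality holds if and only if $F$ has no conjugate points and $\MLS_F=\MLS_{F_0}$.
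\end{theorem}

This is the analogue for closed surfaces of Ivanov's theorem on Finsler discs~\cite{Iva11}.
The proof does not use geodesic currents.
Mart\'inez-Granado and Thurston~\cite{MGT} have attached a dual current to every reversible metric, but they also show that symmetry is essential for this duality.

\medskip

By a theorem of Croke, Fathi and Feldman~\cite{CFF}, two Riemannian metrics with the same marked length spectrum on a closed orientable surface of genus at least two are isometric if one is nonpositively curved and the other has no conjugate points.
The equality case of Theorem~\ref{theo:surface} therefore has the following consequence.

\begin{corollary}
Let $g_0$ be a nonpositively curved Riemannian metric on a closed orientable surface of genus at least two.
Every Riemannian metric~$g$ with $\MLS_{g_0}\leq\MLS_g$ and $\area(g)\leq\area(g_0)$ is isometric to~$g_0$.
\end{corollary}

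Our second theorem shows that the higher-dimensional part of the question has a negative answer, whatever the reference metric.

\begin{theorem} \label{theo:high}
There is an integer~$n_0$ with the following property.
Let $F_0$ be any Finsler metric on a closed manifold~$M$ of dimension $n\geq 3$, and let $U\subseteq M$ be a nonempty open set.
\begin{enumerate}
\item There is a Finsler metric~$F$ on~$M$, equal to~$F_0$ outside~$U$, such that
\[
\MLS_{F_0}\leq\MLS_F \qquad\text{and}\qquad \vol(F)<\vol(F_0).
\]
\item If $n\geq n_0$ and $F_0$ is reversible, then $F$ can be chosen reversible.
\end{enumerate}
\end{theorem}

The theorem applies to hyperbolic manifolds, so even Theorem~\ref{theo:CS} fails in high dimension.
It also applies to flat tori, where it gives Finsler tori with less volume than the flat torus of their stable norm.
Burago and Ivanov~\cite{BI} proved that this cannot happen in dimension two, and related the general case to a question of Busemann~\cite{Bus}: does a flat disc in a normed space minimize the Holmes--Thompson volume among orientable surfaces with the same boundary?
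The answer was known to be positive in codimension one and for two-dimensional competitors homeomorphic to a disc, and negative for chains with \emph{rational} coefficients; see~\cite{BI} and the survey~\cite[\S4]{Iva10}.
We obtain counterexamples which are discs.

\begin{corollary} \label{coro:busemann}
For every $n\geq n_0$, there are a finite-dimensional normed space and a flat $n$-disc in it whose boundary also bounds a Lipschitz $n$-disc of smaller Holmes--Thompson volume.
\end{corollary}

The integer~$n_0$ given by the proof is very large, and we do not settle the reversible case in dimensions $3\leq n<n_0$.
Our construction says nothing about Riemannian competitors.
It is not perturbative either; near a simple metric, volume is monotone in the boundary distances~\cite{Iva13}.

\medskip

Section~\ref{sec:outline} describes both arguments.
Sections~\ref{sec:rays} and~\ref{sec:area} contain the proof of Theorem~\ref{theo:surface}.
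The later sections are independent of these two.
In Sections~\ref{sec:systems} and~\ref{sec:multiple}, we introduce fillings and explain how a piece of multiplicity~$k$ saves volume.
Such pieces are produced in Section~\ref{sec:walls} in the reversible case and in Section~\ref{sec:circle} in the nonreversible case.
Theorem~\ref{theo:high} is proved in Section~\ref{sec:proof}, and Section~\ref{sec:open} records what remains open.

\section{Outline of the proofs} \label{sec:outline}

On a surface, the differentials at a point of the Busemann functions of any Finsler metric are cyclically ordered on the unit co-sphere.
This way of estimating area is due to Croke and Kleiner~\cite{CK}, Burago and Ivanov~\cite{BI} and Ivanov~\cite{Iva11}.
We use it to form a mixed area between the Busemann functions of~$F_0$ and those of~$F$, which plays the role of the intersection number of the two Liouville currents in~\cite{CD}.
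Computed along the geodesics of~$F_0$, this quantity is at least~$\area(F_0)$.
By Stokes' formula, it does not change when the Busemann functions of~$F_0$ are replaced equivariantly by functions which are almost $1$-Lipschitz for~$F$.
This shows that it is at most~$\area(F)$.

\medskip

The counterexamples start from the rational chains of Burago and Ivanov: for some integer~$k$, one can fill $k$ times the boundary of a certain flat parallelogram with less than $k$ times its area.
The difficulty is that a manifold has multiplicity one, so this saving is not available.
We overcome it by constructing \emph{almost minimal fillings of a flat region in which a definite part has multiplicity~$k$}.

First, we replace a flat metric by a periodic system of hyperplane walls, in the spirit of~\cite{Cos} and~\cite{CS}.
This changes neither the volume nor the stable norm.
We make the walls cluster in $k$ small blocks.
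Each block behaves like a hemisphere of diameter~$1$, and can be refilled at almost the same cost by a cylinder of depth~$\frac12$ over its boundary.
Some walls are shared by all the blocks.
In high dimension, concentration of measure then implies that, outside a negligible set, boundary points of different blocks are at distance definitely less than~$1$.
The bottom parts of the $k$ cylinders can therefore be identified without creating shortcuts.
This produces the piece of multiplicity~$k$.
For nonreversible metrics, a similar identification is already possible in dimension two.

Once the saving is made, we have an integral chain, which can be turned into a disc since the dimension is at least three.
This gives one norm for which the volume inequality fails.
A layering argument spreads the failure to all smooth norms, and rescaling transfers it to all Finsler manifolds.

\section{Finsler metrics, rays and Busemann functions} \label{sec:rays}

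We refer to~\cite{BCS} for the basic facts of Finsler geometry.

\begin{definition}
A \emph{Finsler metric} on an $n$-manifold~$M$ is a continuous, positively homogeneous function $F:TM\to[0,\infty)$ which is smooth and positive off the zero section, and whose square has positive definite Hessian there along the fibers.
It is \emph{reversible} if $F(-v)=F(v)$.
The unit co-ball $B^*_x\subseteq T_x^*M$ is bounded by a smooth positively curved hypersurface~$U_x^*$.
The \emph{momentum} of a unit vector $v\in T_xM$ is the unique $p\in U_x^*$ with $p(v)=1$.
The \emph{Holmes--Thompson volume} is
\[
\vol(F)=\frac{1}{\epsilon_n}\int_M|B_x^*|\,dx,
\]
where $|\cdot|$ is the Lebesgue measure in the coordinates dual to~$x$ and $\epsilon_n$ is the volume of the Euclidean unit ball.
\end{definition}

In the rest of this section, $M$ is a closed oriented surface of genus at least two, $X$ is its universal cover, $\Gamma$ is the deck group and $o\in X$ is a base point.
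We fix a hyperbolic metric on~$M$ and denote by~$\partial X$ the oriented circle at infinity.
The letter~$C$ stands for various constants depending only on the metrics.

A Finsler metric~$F$ on~$M$ defines a possibly asymmetric distance~$d_F$ on~$X$.
A \emph{ray} is a unit-speed geodesic $c:[0,\infty)\to X$ with $d_F(c(0),c(t))=t$ for all~$t$.
Minimizing segments are uniform quasi-geodesics.
By the Morse lemma~\cite{Mor}, they lie within Hausdorff distance~$C$ of the hyperbolic segments with the same endpoints.
Thus every ray converges to a point of~$\partial X$ and stays within Hausdorff distance~$C$ of the corresponding hyperbolic ray.
Let $\RR(x,\xi)\subseteq U_x^*$ be the set of initial momenta of the rays from~$x$ to~$\xi\in\partial X$.

\begin{lemma} \label{lem:rays}
Let $F$ be any Finsler metric on~$M$.
\begin{enumerate}
\item The sets $\RR(x,\xi)$ are nonempty, and $\{(x,\xi,q)\mid q\in\RR(x,\xi)\}$ is closed. \label{r1}
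\item If $\xi_1,\xi_2,\xi_3$ are distinct and $q_i\in\RR(x,\xi_i)$, then $q_1,q_2,q_3$ are distinct and have the same cyclic order as $\xi_1,\xi_2,\xi_3$.
For fixed~$x$, the set $\RR(x,\xi)$ is a single point for all but countably many~$\xi$. \label{r2}
\item For every~$\xi$, there is a function $f_\xi:X\to\R$ with $f_\xi(y)-f_\xi(x)\leq d_F(x,y)$, such that from every~$x$ there is a ray~$c$ to~$\xi$ with $f_\xi(c(t))=f_\xi(x)+t$.
We have $df_\xi(x)\in\RR(x,\xi)$ wherever $f_\xi$ is differentiable, and $f_\xi$ is differentiable at~$x$ if $\RR(x,\xi)$ is a single point. \label{r3}
\end{enumerate}
\end{lemma}

We call $f_\xi$ a \emph{Busemann function} at~$\xi$. It need not be unique.

\begin{proof}
\eqref{r1}. This follows from the Morse lemma by taking limits of minimizing segments and of rays.

\eqref{r2}. Two distinct rays from~$x$ do not meet again, since a minimizing curve has no corner.
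Three rays with distinct endpoints therefore cut the disc $X\cup\partial X$ into three sectors, which gives the cyclic order.
If $\RR(x,\xi)$ contains two points, then one of the two open arcs between them meets no $\RR(x,\eta)$ with $\eta\neq\xi$.
The arcs obtained for different~$\xi$ are disjoint, so there are countably many of them.

\eqref{r3}. Let $f_\xi$ be a subsequential limit of $d_F(o,z_j)-d_F(\cdot,z_j)$, where $z_j\to\xi$.
Minimizing segments from~$x$ to~$z_j$ subconverge to the required ray~$c$.
If $df_\xi(x)$ exists, it lies in~$B_x^*$ and takes the value~$1$ on~$c'(0)$, so it is the momentum of~$c'(0)$.
If $\RR(x,\xi)=\{q\}$, then by~\eqref{r1} the almost everywhere defined differential of the Lipschitz function~$f_\xi$ tends to~$q$ at~$x$.
Hence $f_\xi$ is differentiable at~$x$.
\end{proof}

If $F_0$ has no conjugate points, its exponential maps on~$X$ are bijective and all its geodesics in~$X$ are minimizing.
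In particular,
\begin{equation} \label{eq:stable}
\MLS_{F_0}(\gamma)=\lim_{j\to\infty}\tfrac1j\,d_{F_0}(o,\gamma^jo)
\end{equation}
for every deck transformation~$\gamma$.
The next lemma is Green's divergence theorem~\cite{Gre}.
We include the proof since our metrics are Finsler.

\begin{lemma} \label{lem:green}
Suppose that $F_0$ has no conjugate points.
Then there is a unique $F_0$-ray from~$x$ to~$\xi$.
Its initial momentum $p_\xi(x)$ is continuous in~$(x,\xi)$, and $\xi\mapsto p_\xi(x)$ is a homeomorphism onto the unit co-sphere of~$F_0$.
The Busemann functions~$f^0_\xi$ of~$F_0$ are of class~$C^1$, with $df^0_\xi=p_\xi$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:rays}, only uniqueness needs a proof.
Let $(t,\theta)$ be polar coordinates at~$x$.
The length of the normal Jacobi field~$\partial_\theta$ is comparable to the solution $J=J_\theta$ of $J''+KJ=0$ with $J(0)=0$ and $J'(0)=1$, where the flag curvature~$K$ is bounded.
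Let $\bar J$ be the solution with $\bar J(-1)=0$ and $\bar J'(-1)=1$.
On $(0,\infty)$, the function $\bar J/J$ is positive with derivative $-\bar J(0)/J^2$.
Thus $\int_1^\infty J^{-2}\,dt<\infty$.
The Riccati equation gives $J'/J\leq C$ for $t\geq1$, so $J(t)^{-2}\leq C\int_t^{t+1}J^{-2}$.
Hence $J(t)\to\infty$.

Two distinct rays from~$x$ to~$\xi$ would be joined by arcs of bounded length in the regions $\{t\geq T\}$, for every~$T$.
Such an arc crosses all the rays in one of the two intervals~$I$ of directions between them.
Its length is thus at least $C^{-1}\int_I\inf_{t\geq T}J_\theta(t)\,d\theta$.
This tends to infinity with~$T$ by monotone convergence, which is a contradiction.
\end{proof}

We will use the hypothesis on the marked length spectra in the following standard form.

\begin{lemma} \label{lem:distance}
If $F_0$ has no conjugate points and $\MLS_{F_0}\leq\MLS_F$, then $d_{F_0}\leq d_F+C$.
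\end{lemma}

\begin{proof}
There is a finite set $\Gamma_0\subseteq\Gamma$ such that, for every $\gamma\in\Gamma$, some $\gamma s$ with $s\in\Gamma_0$ has a hyperbolic axis passing within distance~$C$ of~$o$.
Otherwise, there would be a sequence $\gamma_j\to\infty$ such that the axis of~$\gamma_js$ leaves every compact set, for each fixed~$s$.
We may assume that $\gamma_j^{\pm1}o\to\xi^\pm$.
If $s^{-1}\xi^-\neq\xi^+$, these axes converge to the geodesic from~$s^{-1}\xi^-$ to~$\xi^+$, which is absurd.

An $F_0$-shortest loop in the class of~$\gamma s$ lifts to a minimizing line.
This line follows the axis, so it passes within distance~$C$ of~$o$.
Therefore,
\[
d_{F_0}(o,\gamma so)\leq\MLS_{F_0}(\gamma s)+C\leq\MLS_F(\gamma s)+C\leq d_F(o,\gamma so)+C.
\]
The lemma follows since $\Gamma_0$ is finite and $M$ is compact.
\end{proof}

\section{The area inequality on surfaces} \label{sec:area}

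We keep the notation of the previous section.
Assume that $F_0$ has no conjugate points and that $\MLS_{F_0}\leq\MLS_F$.
The symbols $B_x^*$, $\RR(x,\xi)$ and~$f_\xi$ refer to~$F$.

Let $UM$ and~$UX$ be the unit tangent bundles of~$F_0$, with geodesic flow~$\phi_t$.
The invariant Liouville measure on~$UM$ is $m=dx\otimes(p\wedge dp)$, where $p$ runs over the unit co-sphere of~$F_0$ at~$x$.
Its total mass is $2\pi\area(F_0)$.

For $v\in U_xX$, let $c_v$ be the $F_0$-ray tangent to~$v$ and let $\xi(v)$ be its endpoint.
If $\RR(x,\xi(v))$ is a single covector~$q$, we set
\[
a(v)=q(v).
\]
By Lemmas~\ref{lem:rays} and~\ref{lem:green}, this defines a bounded Borel function outside a countable subset of each fiber.
It descends to~$UM$.

Let $K_x\subseteq B_x^*$ be the convex hull of the closed set $\bigcup_\xi\RR(x,\xi)$.
Denote by~$V$ the mixed area of planar convex sets, normalized by $V(K,K)=|K|$.

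\begin{proposition} \label{prop:mixed}
We have
\[
\int_{UM}a\,dm\leq2\int_MV(B_x^*,K_x)\,dx.
\]
\end{proposition}

\begin{proof}
Fix $\lambda>1$ and define
\[
u(x,\xi)=\sup_{y\in X}\left(f^0_\xi(y)-f^0_\xi(x)-\lambda\,d_F(x,y)\right).
\]
By Lemma~\ref{lem:distance}, only the points~$y$ with $d_F(x,y)\leq C/(\lambda-1)$ matter.
Hence $u$ is continuous and $\Gamma$-invariant on $X\times\partial X$.
The function $g_\xi=f^0_\xi+u(\cdot,\xi)$ satisfies $g_\xi(x')-g_\xi(x)\leq\lambda\,d_F(x,x')$.
Thus $dg_\xi(x)\in\lambda B_x^*$ almost everywhere.

Let $(\xi_i)_{i\in\Z/N\Z}$ be a cyclically ordered finite subset of~$\partial X$.
We write $f_i$, $g_i$, $u_i$, $p_i$ for the objects attached to~$\xi_i$.
For almost every~$x$, the covectors~$df_i(x)$ are the successive vertices of a convex polygon contained in~$K_x$.
By the formula for the mixed area with a polygon, and by monotonicity,
\begin{equation} \label{eq:polygon}
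\sum_idg_i\wedge(df_{i+1}-df_i)\leq2\lambda\,V(B_x^*,K_x)\,dx.
\end{equation}
Choose a smooth compactly supported function $\psi\geq0$ on~$X$ with $\sum_{\gamma\in\Gamma}\psi\circ\gamma=1$.
Multiply~\eqref{eq:polygon} by~$\psi$ and integrate.
Since $dg_i=p_i+du_i$, summation by parts and Stokes' formula turn the left-hand side into
\begin{equation} \label{eq:two}
\int_X\psi\sum_idf_i\wedge(p_i-p_{i-1})-\int_Xd\psi\wedge\sum_iu_i\,(df_{i+1}-df_i).
\end{equation}

Now let the finite set increase to a countable dense subset of~$\partial X$.
By Lemma~\ref{lem:rays}.\eqref{r2}, every selection $\xi\mapsto q_\xi(x)\in\RR(x,\xi)$ has variation at most the length of~$U_x^*$, and two selections agree outside a countable set.
The map $\xi\mapsto p_\xi(x)$ is continuous and also has bounded variation.
The two sums in~\eqref{eq:two} are therefore uniformly bounded Riemann--Stieltjes sums.
For almost every~$x$, they converge to
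\[
\oint_{\partial X}q_\xi(x)\wedge d_\xi p_\xi(x)
\qquad\text{and}\qquad
\omega(x)=\oint_{\partial X}u(x,\xi)\,d_\xi q_\xi(x).
\]
The bounded measurable one-form~$\omega$ does not depend on the selection, so it is $\Gamma$-invariant.
Since $\sum_\gamma d(\psi\circ\gamma)=0$, we get $\int_Xd\psi\wedge\omega=0$.

If $p$ is the $F_0$-momentum of~$v$, then the tangent~$dp$ to the co-sphere vanishes on~$v$.
Hence $q\wedge dp=q(v)\,p\wedge dp$ for every covector~$q$.
By dominated convergence, \eqref{eq:two} thus tends to $\int_{UM}a\,dm$.
We conclude by letting $\lambda\to1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:surface}]
Suppose first that $M$ is orientable.
For $T\geq0$, set
\[
A(v,T)=\int_0^T\left(a(\phi_tv)-1\right)dt.
\]
By Fubini's theorem, for almost every~$v$ the value $a(\phi_tv)$ is defined for almost every~$t$.
By Lemma~\ref{lem:rays}.\eqref{r3}, it is then the derivative of $f_{\xi(v)}(c_v(t))$.
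Thus $A(v,T)+T$ is the increment of~$f_{\xi(v)}$ along $c_v|_{[0,T]}$.
The point~$c_v(T)$ is within distance~$C$ of an $F$-ray from~$c_v(0)$ along which $f_{\xi(v)}$ grows at unit speed.
Together with Lemma~\ref{lem:distance}, this gives
\begin{equation} \label{eq:A}
A(v,T)\geq d_F(c_v(0),c_v(T))-T-C\geq-2C.
\end{equation}
Integrating over~$UM$, dividing by~$T$ and letting $T\to\infty$, we obtain $\int a\,dm\geq m(UM)$.
By Proposition~\ref{prop:mixed},
\begin{equation} \label{eq:chain}
2\pi\area(F_0)\leq\int_{UM}a\,dm\leq2\int_MV(B_x^*,K_x)\,dx\leq2\pi\area(F).
\end{equation}

Assume that the areas are equal.
Then $V(B_x^*,K_x)=V(B_x^*,B_x^*)$ for almost every~$x$.
The mixed area is half the integral of the support function of~$K_x$ against the surface area measure of~$B_x^*$, which has full support.
Hence $K_x=B_x^*$.
By strict convexity, every $F$-geodesic starting from~$x$ is a ray.
This extends to all~$x$ by continuity, so $F$ has no conjugate points.

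The first inequality in~\eqref{eq:chain} is also an equality, so $\int A(v,T)\,dm=0$ for every~$T$.
The function $W(v)=\inf_{T\geq0}A(v,T)$ is essentially bounded by~\eqref{eq:A}, and it satisfies $W(v)\leq A(v,T)+W(\phi_Tv)$.
The two sides have the same integral, so they agree almost everywhere.
Therefore $A(v,T)\leq C$ almost everywhere.
By~\eqref{eq:A} and continuity, $d_F\leq d_{F_0}+C$.
Thus $d_F-d_{F_0}$ is bounded, and \eqref{eq:stable} applied to both metrics gives $\MLS_F=\MLS_{F_0}$.

If $M$ is not orientable, we apply this argument to its orientable double cover, and use~\eqref{eq:stable} on~$M$ itself in the last step.
Finally, if $F$ has no conjugate points and $\MLS_F=\MLS_{F_0}$, the area inequality holds in both directions.
\end{proof}

\section{Systems of functions and fillings} \label{sec:systems}

From now on, metrics are described by their $1$-Lipschitz functions.
All polyhedra are compact, and all chains are polyhedral with integer coefficients.
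All convex bodies contain the origin in their interior.

\begin{definition}
A \emph{system} on a polyhedron, or on a subset of~$\R^n$, is a finite family $f=(f_i)$ of Lipschitz functions.
It is \emph{symmetric} if it is stable under $f_i\mapsto-f_i$.
The \emph{volume} of a cell~$\sigma$, and that of a chain $c=\sum c_\sigma\sigma$ with nonoverlapping cells, are
\[
\vol_f(\sigma)=\int_\sigma\left|\conv\{d(f_i|_\sigma)(x)\}\right|dx
\qquad\text{and}\qquad
\vol_f(c)=\sum|c_\sigma|\vol_f(\sigma).
\]
We omit the index~$f$ when the system is clear.

Let $z$ be a cycle in a polyhedron~$Z$ carrying a system.
A \emph{filling} of~$z$ is a chain~$c$ with $\partial c=z$ in a polyhedron $P\supseteq Z$, together with an extension of the system to~$P$.
Every cycle has a filling in the cone over~$Z$.
\end{definition}

For a symmetric system, $\vol_f$ is $\epsilon_n$ times the Holmes--Thompson volume of the map~$(f_i)$ into a finite-dimensional $\ell^\infty$ space.
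The \emph{product} of two systems $f$ and~$g$ is the system $(f_i(x)+g_j(y))_{i,j}$.
It satisfies $\vol(c\times c')=\vol_f(c)\vol_g(c')$.

The statements of Sections~\ref{sec:systems}, \ref{sec:multiple} and~\ref{sec:proof} have a general version and a \emph{symmetric version}, in which all systems and convex sets are symmetric.
The proofs are the same, provided that opposite functions are always modified in opposite ways.

\medskip

The first lemma is a form of McShane's extension theorem.

\begin{lemma} \label{lem:extension}
Let $Z\subseteq P$ be polyhedra, and let $K$ be a measurable field of compact convex sets in the cotangent spaces of the $n$-cells of~$P$.
Let $(h_z)_{z\in Z}$ be uniformly Lipschitz functions on~$P$ with $h_z(z)=0$ and $dh_z\in K$ almost everywhere.
If a system~$f$ on~$Z$ satisfies
\[
f_i(z')-f_i(z)\leq h_z(z')\qquad\text{for all } i \text{ and all } z,z'\in Z,
\]
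then it extends to~$P$ with $df_i\in K$ almost everywhere.
\end{lemma}

\begin{proof}
The function $\inf_z(f_i(z)+h_z)$ extends~$f_i$.
It is a uniform limit of minima over finite sets, whose differentials lie in~$K$ almost everywhere.
This condition is convex and closed in~$L^2$, so it passes to weak limits.
\end{proof}

In dimension at least three, the topology of a filling is irrelevant.
This is due to Gromov~\cite[Appendix~2]{Gro} and White~\cite{Whi}, and we recall the argument.

\begin{lemma} \label{lem:topology}
Let $Q$ be a parallelepiped of dimension $n\geq3$ with a system on~$\partial Q$, and let $c$ be a filling of~$\partial Q$.
Then the system extends to~$Q$ with $\vol(Q)=\vol(c)$.
\end{lemma}

\begin{proof}
Triangulate the polyhedron so that $c$ and~$\partial Q$ are simplicial, keep its $n$-skeleton, and cone off its $(n-2)$-skeleton.
The $(n-1)$-skeleton~$P'$ of the resulting complex is $(n-2)$-connected.
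It is thus simply connected, and $\pi_{n-1}(P')=H_{n-1}(P')$.

Choose $\sum|c_\sigma|$ disjoint $n$-simplices in the interior of~$Q$.
Map them affinely onto the simplices of~$c$, respecting multiplicities and orientations.
Let $Q'$ be the closure of their complement.
Together with the inclusion of~$\partial Q$, we obtain a map $\partial Q'\to P'$ representing the homology class of $\partial Q-\partial c=0$.
Since $Q'$ is a sphere with holes, this map extends to a piecewise linear map $Q'\to P'$.
Pull back the system to~$Q$.
The part~$Q'$ has zero volume because $\dim P'<n$.
\end{proof}

\begin{definition}
A system on~$\R^n$ is \emph{periodic} if $f_i=p_i+u_i$, where the~$p_i$ are linear and the~$u_i$ are invariant under a common lattice.
We set $K(f)=\conv\{p_i\}$.
The \emph{mean volume} of~$f$ is $\vol_f(Q)/|Q|$, where $Q$ is a fundamental parallelepiped of the lattice.
The system is \emph{balanced} if $K(f)$ is a convex body and the mean volume equals~$|K(f)|$.

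A convex body $K\subseteq(\R^n)^*$ is \emph{compressible} if there is a periodic system~$f$ with $K\subseteq K(f)$ and mean volume less than~$|K|$.
In the symmetric version, we say that $K$ is \emph{symmetrically compressible}.
\end{definition}

Multiplying~$f$ by a constant slightly larger than~$1$ shows that compressibility is an open condition for the Hausdorff distance.
Taking the product with the system $(t,-t)$ on~$\R$ shows that $K\times[-1,1]$ is compressible whenever $K$ is.

\section{Multiple fillings of a parallelogram} \label{sec:multiple}

Let $g$ be the symmetric system on~$\R^6$ formed by the linear functions
\[
\pm\left(x_1+\dots+x_j-\tfrac12(x_1+\dots+x_6)\right),\qquad0\leq j\leq5.
\]
Let $D$ be the parallelogram spanned by $b_1=(1,1,1,1,1,1)$ and $b_2=(1,2,3,4,5,6)$, and let $\Pi$ be its plane.

The phenomenon in the next proposition was found by Burago and Ivanov~\cite{BI}, building on the nonconvexity theorem of Busemann, Ewald and Shephard~\cite{BES}.
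We give a short proof for our example.

\begin{proposition} \label{prop:BI}
There are an integer $k\geq2$ and a $2$-chain~$S$ in~$\R^6$ such that
\[
\partial S=k\,\partial D\qquad\text{and}\qquad\vol_g(S)\leq\tfrac{34}{35}\,k\vol_g(D).
\]
\end{proposition}

\begin{proof}
On any plane, the differentials of the system are the vertices of a closed polygon with successive sides $dx_1,\dots,dx_6,-dx_1,\dots,-dx_6$.
For the coordinate square~$D_{ij}$ spanned by~$e_i$ and~$e_j$, this polygon is a unit square, so $\vol(D_{ij})=1$.
For~$D$, it is a convex dodecagon with sides $\pm(1,i)$, so $\vol(D)=\sum_{i<j}(j-i)=35$.
For the parallelogram~$D_*$ spanned by $e_1-e_3+e_5$ and $e_2-e_4+e_6$, it is a unit square traversed three times, so $\vol(D_*)=1$.

The bivector of~$D$ has coordinates $j-i$, for $i<j$.
The coordinates~$\eta_{ij}$ of the bivector of~$D_*$ lie in $\{-1,0,1\}$ and have sum~$3$.
Hence the chain
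\[
S_0=D_*+\sum_{i<j}(j-i-\eta_{ij})\,D_{ij}
\]
has nonnegative coefficients, volume $1+32=33$, and the same total bivector as~$D$.
Thus $D-S_0$ projects to a null-homologous cycle of $\R^6/\Z^6$.
Complete $b_1,b_2$ to a basis of~$\Z^6$, with associated translations $\tau_1,\dots,\tau_6$.
Lifting a bounding chain, we find $2$-chains~$E_j$ such that
\[
D-S_0-\sum_{j=1}^6(E_j-\tau_jE_j)
\]
is a boundary in~$\R^6$.

Sum this relation over the translations $\tau_1^{m_1}\cdots\tau_6^{m_6}$ with $0\leq m_1,m_2<L^2$ and $0\leq m_3,\dots,m_6<L$.
The terms involving the~$E_j$ telescope to a chain of volume~$O(L^7)$.
The copies of~$D$ form $k=L^4$ translates of the dilated parallelogram~$L^2D$ by vectors of length~$O(L)$.
Their boundaries can be joined to $\partial(L^2D)$ by cylinders of total volume~$O(L^7)$.
Thus $k\,\partial(L^2D)$ bounds a chain of volume at most $33L^8+O(L^7)$, whereas $k\vol(L^2D)=35L^8$.
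It remains to take $L$ large and to rescale.
\end{proof}

The integer~$k$ is fixed from now on.

\begin{lemma} \label{lem:product}
Let $f$ be a balanced system on~$\R^n$, $n\geq2$, with fundamental parallelepiped~$Q$, and let $c$ be a filling of~$\partial Q$.
\begin{enumerate}
\item If $\vol(c)<\vol(Q)$, there is a compressible body in dimension $n+1$. \label{p1}
\item If $c=c_0+kc_1$ with $\vol(c_0)+\frac{34}{35}k\vol(c_1)<\vol(Q)$, there is a compressible body in dimension $n+2$. \label{p2}
\end{enumerate}
\end{lemma}

\begin{proof}
Glue $Q$ to the filling along~$\partial Q$, and let $B$ be a filling of the cycle $c-Q$.

\eqref{p1}. Take the product with the system $(t,-t)$ and set $D'=[0,N]$.
The chain $c\times D'-(-1)^nB\times\partial D'$ has boundary $\partial(Q\times D')$ and volume at most $2N\vol(c)+O(1)$.
This is less than $\vol(Q\times D')$ for large~$N$.

\eqref{p2}. Take the product with~$g$.
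Let $E$ be a $3$-chain in~$\R^6$ with $\partial E=S-kD$.
Let $D'$ be the dilate of~$D$ by a factor~$N$, tiled by $(Nj)^2$ copies of~$D$ scaled by~$1/j$.
Let $S'$ and~$E'$ be the sums of the corresponding copies of $S$ and~$E$.
Then $\vol(S')\leq\frac{34}{35}k\vol(D')$ and $\vol(E')=O(N^2/j)$.
The chain
\[
c_0\times D'+c_1\times S'+(-1)^n\,\partial c_1\times E'-(-1)^nB\times\partial D'
\]
has boundary $\partial(Q\times D')$ and volume at most
\[
\left(\vol(c_0)+\tfrac{34}{35}k\vol(c_1)\right)\vol(D')+O(N^2/j)+O(N).
\]
This is less than $\vol(Q\times D')$ when $j$ and~$N$ are large.

In both cases, the product system on $\R^n\times\R$, respectively $\R^n\times\Pi$, is balanced with fundamental parallelepiped $Q\times D'$.
By Lemma~\ref{lem:topology}, we can decrease its volume on $Q\times D'$ without changing it on the boundary.
Repeating this modification periodically decreases the mean volume and preserves the linear parts.
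\end{proof}

\section{Wall systems and fillings with a multiple piece} \label{sec:walls}

Let $\varphi(t)=\max\{-\frac12,\min\{t,\frac12\}\}$.

\begin{definition}
Finitely many Lipschitz functions~$G_w$ with weights $\mu_w>0$ \emph{generate} the symmetric system of all the sums $\sum_w\pm\mu_wG_w$.
A \emph{wall system} on~$\R^n$ is a system generated by functions $G_w=\varphi\circ\ell_w$, where the~$\ell_w$ are affine functions whose linear parts have integer coefficients and span~$(\R^n)^*$.
\end{definition}

The convex hull of the differentials of a generated system is the zonotope $\sum_w\mu_w[-dG_w,dG_w]$.
On an $n$-cell, its volume is
\begin{equation} \label{eq:zonotope}
2^n\sum_{|I|=n}\mu_I\left|\det(dG_w)_{w\in I}\right|,\qquad\text{where }\mu_I=\prod_{w\in I}\mu_w.
\end{equation}
The largest increment of a function of the system between two points $z$ and~$z'$ is
\begin{equation} \label{eq:cut}
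\sum_w\mu_w\,|G_w(z')-G_w(z)|.
\end{equation}

\begin{lemma} \label{lem:periodic}
On any bounded subset of~$\R^n$, a wall system coincides with a balanced symmetric system, which has a fundamental cube containing this subset in its interior.
\end{lemma}

\begin{proof}
For large~$T$, let $\varphi_T$ be equal to~$\varphi$ on $[-\frac T2,\frac T2]$ and satisfy $\varphi_T(t+T)=\varphi_T(t)+1$.
The functions $\varphi_T\circ\ell_w$ generate a $T\Z^n$-periodic system~$f$, with $K(f)=\sum_wT^{-1}\mu_w[-d\ell_w,d\ell_w]$.
If $n$ forms~$d\ell_w$ are independent, they define a covering of the torus $\R^n/T\Z^n$ by itself.
The nonnegative function $\prod_w\varphi_T'\circ\ell_w$ then has mean~$T^{-n}$.
By~\eqref{eq:zonotope}, the mean volume of~$f$ is~$|K(f)|$.
\end{proof}

The following is the main step in the proof of Theorem~\ref{theo:high}.

\begin{proposition} \label{prop:symmetric}
There are symmetrically compressible bodies in all sufficiently large dimensions.
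\end{proposition}

We first choose the directions of the walls.
Set
\[
\beta=\frac1{4k},\qquad\rho_0=\frac{1-\beta}2+\frac\beta8,\qquad r_0=\frac12-\frac\beta8,\qquad m=\left\lfloor\frac n{2k}\right\rfloor.
\]
We take $n$ large, so that $n>k(m+1)$, and write $x=(x_1,x',x'')\in\R\times\R^m\times\R^{n-m-1}$.
Let $\PP$ be a finite set of integral linear forms with positive $x_1$-coefficient, called \emph{private}.
Let $\Sh$ be a finite set of nonzero integral linear forms depending only on~$x'$, called \emph{shared}.
Let $\mu=(\mu_a)$ be a probability measure on $\PP\cup\Sh$ with $\mu(\Sh)=\beta$.
A line through the origin is \emph{good} if both of its unit vectors~$y$ satisfy
\[
\mu\{a\in\PP\mid a(y)\geq0\}\leq\rho_0.
\]

\begin{lemma} \label{lem:random}
For large~$n$, one can choose $\PP$, $\Sh$ and~$\mu$ so that each of the following events has probability at least $1-n^{-2}$:
\begin{enumerate}
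\item $n$ forms drawn independently from~$\mu$ are linearly independent;
\item the kernels of $n-1$ forms drawn independently from~$\mu$ intersect in a good line.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the directions of the forms matter.
Consider first the measure~$\mu_\infty$ for which the private forms are uniform on their half-sphere and the shared forms are uniform on their $(m-1)$-sphere.
The expected number of shared forms in either sample is at most $n/4k$.
By Hoeffding's inequality, this number exceeds~$m$ with probability exponentially small in~$n$.
When it does not, the forms are almost surely linearly independent.

The law of the kernel of a random form is invariant under the orthogonal group of the variables $(x_1,x'')$.
Let $y$ be a unit vector in the intersection of $n-1$ such kernels.
By invariance, $|y_1|$ is stochastically dominated by the absolute value of a coordinate of a uniform point of~$S^{n-m-1}$.
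Hence $|y_1|\geq\beta/8$ has probability at most $2e^{-(n-m)\beta^2/128}$; see~\cite[Lemma~2.2]{Bal}.
If $|y_1|\leq\beta/8$, then
\[
\mu_\infty\{a\text{ private}\mid a(y)\geq0\}=(1-\beta)\left(\frac12+\frac{\arcsin y_1}\pi\right)\leq\rho_0-\frac\beta{16}.
\]

Now approximate the private and shared parts of~$\mu_\infty$ weakly by finitely supported measures on rational directions.
For a close enough approximation, every line with $|y_1|\leq\beta/8$ is good, by compactness.
The conditions that $n$ forms are independent, and that $n-1$ forms are independent with $|y_1|<\beta/8$, are open.
Their probabilities therefore remain above $1-n^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:symmetric}]
We verify the hypothesis of the symmetric version of Lemma~\ref{lem:product}.\eqref{p2} for large~$n$.

\medskip

\emph{Step 1. One block.}
Consider the wall system generated by the functions $\varphi\circ a$, $a\in\PP\cup\Sh$, with weights~$\mu_a$.
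Let $Q_0$ be a large cube centered at the origin and let $Y=\partial Q_0$.
Denote by $Z(y)\subseteq T_y^*Y$ the zonotope of the system restricted to~$Y$.
For $y,y'\in Y$, set
\begin{gather*}
d(y,y')=\sum_{a\in\PP\cup\Sh}\mu_a\,|\varphi(a(y))-\varphi(a(y'))|\leq1,\\
\rho(y)=\sum_{a\in\PP}\mu_a\left(\varphi(a(y))+\tfrac12\right),\qquad e(y)=\max\{\rho(y)-\rho_0,0\}\leq\tfrac12.
\end{gather*}
The differentials of $d(y,\cdot)$ and~$e$ lie in~$Z$ almost everywhere.
With $v_n=2^n/n!$, we claim that for $Q_0$ large enough,
\begin{equation} \label{eq:block}
\vol(Q_0)\geq(1-n^{-2})\,v_n,\qquad\int_Y|Z|\leq n\,v_n,\qquad\int_{\{e>0\}}|Z|\leq\frac{v_n}n.
\end{equation}

Indeed, by~\eqref{eq:zonotope}, each independent set~$I$ of $n$ forms contributes $2^n\mu_I$ to~$\vol(Q_0)$.
This gives the first estimate by Lemma~\ref{lem:random}.
Next, let $I$ be an independent set of $n-1$ forms.
The tube $\{|a|\leq\frac12\text{ for all }a\in I\}$ meets~$Y$ in two patches, and the forms of~$I$ map each patch bijectively onto a unit cube.
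So $I$ contributes $2\cdot2^{n-1}\mu_I$ to $\int_Y|Z|$, and the total is at most $2^n/(n-1)!=nv_n$.
Finally, let $y$ be a unit vector on the axis of the tube.
If $Q_0$ is large, every form~$a$ with $a(y)<0$ satisfies $\varphi\circ a=-\frac12$ on the patch in the direction of~$y$.
Thus $e$ vanishes on both patches when the axis is good.
The third estimate follows from Lemma~\ref{lem:random}.

\medskip

\emph{Step 2. A model with $k$ blocks.}
Take disjoint copies $Q_1,\dots,Q_k$ of~$Q_0$, with boundaries $Y_1,\dots,Y_k$.
The \emph{model system} on their union is generated by the following functions.
\begin{itemize}
\item For $a\in\PP$ and $1\leq j\leq k$, the function~$G_{a,j}$ equals $\varphi\circ a$ on~$Q_j$ and $-\frac12$ on the other blocks. Its weight is~$\mu_a$.
\item For $a\in\Sh$ and $s\in\{\pm1\}^k$, the function~$G_{a,s}$ equals $s_j\,\varphi\circ a$ on~$Q_j$, for every~$j$. Its weight is $2^{-k}\mu_a$.
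\end{itemize}
On each block, the zonotopes are those of Step~1.
For two points $y,y'$ of the same~$Y_j$, the increment~\eqref{eq:cut} equals $d(y,y')$.
Suppose that $y\in Y_j$ and $y'\in Y_i$ with $i\neq j$.
The private functions contribute $\rho(y)+\rho(y')$.
The shared functions contribute at most~$\beta/2$, because $\frac12(|t-t'|+|t+t'|)=\max\{|t|,|t'|\}$.
The increment is therefore at most
\begin{equation} \label{eq:cross}
\rho(y)+\rho(y')+\frac\beta2\leq2r_0+e(y)+e(y').
\end{equation}

\medskip

\emph{Step 3. Merging the blocks.}
Let $P$ be obtained from the cylinders $Y_j\times[0,\frac12]$ by identifying all the parts $Y_j\times[r_0,\frac12]$ with a single copy of $Y\times[r_0,\frac12]$, and attaching a cone over $Y\times\{\frac12\}$.
We regard $Y_j$ as $Y_j\times\{0\}$.
Let $c'$ be the sum of the $k$ \emph{collars} $Y_j\times[0,r_0]$, and let $c_1$ be the sum of the common cylinder and the cone.
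With suitable orientations, $\partial(c'+kc_1)=\sum_jY_j$.

Denote by~$r$ the second coordinate, and set
\[
\Sigma(y)=\conv\left(Z(y)\cup\{\pm dr\}\right),\qquad\theta(y,r)=e(y)\left(1-\frac r{r_0}\right).
\]
Define a field of symmetric convex sets by $K=\Sigma+[-d\theta,d\theta]$ on the collars, $K=\Sigma$ on the common cylinder, and $K=\{0\}$ on the cone.
For $y\in Y$, let
\[
H_y(y',r)=\min\left\{\max\{d(y,y'),r\},\,1-r\right\}.
\]
This function has its differential in~$\Sigma$, is at least~$r_0$ for $r=r_0$, and equals~$\frac12$ for $r=\frac12$.
For $y\in Y_j$, define
\[
h_y(y',r)=
\begin{cases}
H_y(y',r)+|e(y)-\theta(y',r)|&\text{on the $j$-th collar},\\
H_y(y',r)+e(y)&\text{on the common cylinder},\\
\max\{H_y(y',r_0),\,2r_0-r\}+e(y)+\theta(y',r)&\text{on the other collars},
\end{cases}
\]
and extend it by a constant over the cone.
The three formulas agree for $r=r_0$.
The functions~$h_y$ are uniformly Lipschitz, with $h_y(y)=0$ and $dh_y\in K$.
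Moreover, $h_y\geq d(y,\cdot)$ on~$Y_j$, and $h_y\geq2r_0+e(y)+e$ on the other~$Y_i$.
By~\eqref{eq:cross} and Lemma~\ref{lem:extension}, the model system extends from $\bigcup_jY_j$ to a symmetric system on~$P$ with differentials in~$K$.

Let us estimate its volume.
We have $|\Sigma|=\frac2n|Z|$.
Since $de\in Z$ and $e/r_0\leq2$, we have $d\theta\in3\Sigma$.
Also, $d\theta=0$ almost everywhere on $\{e=0\}$.
The volume of an $n$-dimensional convex set is at least $\frac1n$ times the length of any chord times the volume of the projection along this chord.
It follows that $|\Sigma+[-d\theta,d\theta]|\leq(1+3n)|\Sigma|$.
By~\eqref{eq:block},
\[
\vol(c')\leq k\,r_0\,\frac2n\left(n\,v_n+3n\,\frac{v_n}n\right)\leq k\,v_n\left(1-\frac\beta4+\frac3n\right)
\]
and
\[
\vol(c_1)\leq\left(\frac12-r_0\right)\frac2n\,n\,v_n=\frac\beta4\,v_n.
\]
Since $\beta$ does not depend on~$n$, we obtain for large~$n$
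\begin{equation} \label{eq:gain}
\vol(c')+\tfrac{34}{35}\,k\vol(c_1)\leq k\,v_n\left(1-\frac\beta{140}+\frac3n\right)<k\vol(Q_0).
\end{equation}

\medskip

\emph{Step 4. Realizing the model by hyperplanes.}
Write the coordinates on a new copy of~$\R^n$ as $t_1,\dots,t_k\in\R$, $z_1,\dots,z_k\in\R^m$, and $n-k(m+1)$ further coordinates.
Let $o_j$ be the point whose only nonzero coordinate is $t_j=1$.
Let $\delta$ be the inverse of a large integer.
Let $A_j$ be the linear isomorphism which sends $x_1$ to the coordinate~$t_j$ with factor~$\delta^3$, sends $x'$ to~$z_j$ with factor~$\delta$, and sends $x''$ to the remaining coordinates with factors~$\pm\delta^2$.
We choose the signs so that $\det A_j>0$, and we set $\iota_j(x)=o_j+A_jx$.
For small~$\delta$, the blocks $\iota_j(Q_0)$ are disjoint.

Consider the wall system defined, with the weights of Step~2, by the affine functions
\[
\ell_{a,j}=a\circ\iota_j^{-1}\quad(a\in\PP),\qquad\ell_{a,s}=\delta^{-1}\sum_{i=1}^ks_i\,a(z_i)\quad(a\in\Sh).
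\]
Their linear parts have integer coefficients.
On~$Q_0$, we have
\[
\ell_{a,j}\circ\iota_j=a,\qquad\ell_{a,j}\circ\iota_i=-a_1\delta^{-3}+O(\delta^{-2})\quad(i\neq j),\qquad\ell_{a,s}\circ\iota_j=s_j\,a+O(\delta),
\]
where $a_1>0$ is the $x_1$-coefficient of~$a$.
As $\delta\to0$, the pullback of this wall system by~$\iota_j$ thus converges uniformly to the model system on~$Q_j$.
The differentials are bounded and converge almost everywhere.
Hence $\vol(\iota_j(Q_0))\to\vol(Q_0)$, and the linear homotopy between the two systems on $Y_j\times[0,1]$ has volume tending to zero.

By Lemma~\ref{lem:periodic}, the wall system agrees on the blocks with a balanced symmetric system whose fundamental cube~$Q$ contains them.
Let $c_0$ be the sum of the complement of the blocks in~$Q$, the $k$ homotopies and~$c'$.
Then $c_0+kc_1$ is a filling of~$\partial Q$, and
\[
\vol(c_0)\leq\vol(Q)-k\vol(Q_0)+\vol(c')+o(1).
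\]
By~\eqref{eq:gain}, Lemma~\ref{lem:product}.\eqref{p2} applies for small~$\delta$.
\end{proof}

\section{A nonreversible filling of the circle} \label{sec:circle}

In our normalization, the round hemisphere bounded by a circle of length~$2$ has volume~$2$.
By Ivanov's theorem~\cite{Iva11}, no Finsler disc fills this circle more cheaply, reversible or not.
We now show that an integral chain can do so if the extension is not required to be symmetric.

\begin{proposition} \label{prop:circle}
There is a constant $v<2$ such that every system of $1$-Lipschitz functions on the circle $Y=\R/2\Z$ admits a filling of volume at most~$v$.
\end{proposition}

\begin{proof}
Set $\ell=2/k$ and let $b\in(0,1)$ be small.
We construct a polyhedron $P\supseteq Y$ on which the rotations of~$Y$ act, an invariant field~$K$, and a Lipschitz function~$H$ with $dH\in K$ which equals the distance from~$0$ on~$Y$.
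Lemma~\ref{lem:extension} will then apply to the rotated copies of~$H$.
The polyhedron has three parts.

\medskip

\emph{The first annulus} is $Y\times[b,1]$, with $Y$ identified with $Y\times\{1\}$.
For $0\leq t\leq2$, set
\[
H(t,s)=\min\{t,\,s(2-t)\}.
\]
Its differential lies in the triangle~$K$ with vertices $dt$, $-s\,dt$ and $-s\,dt+\frac2{1+s}\,ds$, which has area~$1$.
The integral of~$|K|$ over this annulus is $2(1-b)$.

\medskip

\emph{The second annulus} is $Y\times[0,1]$.
For $0\leq t\leq2$, set
\[
H(t,s)=\max_{0\leq j<k}\min\{t-j\ell,\;b(2-t)-sb(k-1-j)\ell\}.
\]
This vanishes for $t=0$ and $t=2$.
For $s=0$, it equals $\min\{t,b(2-t)\}$, and we glue this end to the free end of the first annulus.
For $s=1$, it is the $\ell$-periodic function given on $[0,\ell]$ by
\[
T(t)=\min\{t,\,b(\ell-t)\}.
\]
We wrap this end $k$ times around the circle $Y'=\R/\ell\Z$.
The differential of~$H$ lies in the triangle~$K$ with vertices $dt$, $-b\,dt$ and $-b\,dt-b(2-\ell)\,ds$.
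The integral of~$|K|$ over this annulus is $b(1+b)(2-\ell)$.

\medskip

\emph{The disc} bounded by~$Y'$ is counted with multiplicity~$k$.
Let $\Lambda_0$ be the dodecagon of the system~$g$ on the plane~$\Pi$ of Section~\ref{sec:multiple}.
Choose linear coordinates $(t,r)$ on~$\Pi$ and write covectors as $p\,dt+q\,dr$.
We can arrange that $\Lambda_0$ projects onto $[-\frac12,\frac12]$ in the $p$-axis and has no side parallel to the $q$-axis.
After rescaling~$r$, the length of its chord over~$p$ is a $\frac12$-Lipschitz function of~$p$.
Let $\Lambda=(1+b)\Lambda_0+\zeta$ be a translate of $(1+b)\Lambda_0$ which projects onto $[-b,1]$ and contains the origin.
The length~$w(p)$ of its chord over~$p$ is $\frac12$-Lipschitz and vanishes at $-b$ and~$1$.
Set
\[
\tau=\max T=\frac{b\ell}{1+b},\qquad W(p)=\tau\min\left\{1-p,\,1+\frac pb\right\},\qquad\omega=W-\tau w.
\]
The function~$\omega$ vanishes at $-b$ and~$1$, increases on $[-b,0]$ and decreases on $[0,1]$.

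The disc consists of two successive layers and a cone.
The first layer is $Y'\times[0,\tau]$, with $K=\Lambda$.
The second is $Y'\times[0,\omega(0)]$, with
\[
K(t,r)=\{p\,dt+q\,dr\mid p\in[-b,1],\ \omega(p)\geq r,\ |q|\leq\tfrac12\}.
\]
On the cone over the last circle, $K=\{0\}$.
The integral of~$|K|$ over the disc is
\[
\ell\int_{-b}^1(\tau w+\omega)\,dp=\ell\int_{-b}^1W\,dp=\frac{b\ell^2}2.
\]

Measure the length of paths in the two layers with the support function of~$K$.
Consider a path with both endpoints on~$Y'$, along which $t$ changes by $\Delta\in\R$.
We claim that its length is at least
\begin{equation} \label{eq:path}
\min\left\{\tau,\,\max\{\Delta,-b\Delta\}\right\}.
\end{equation}
If the path stays in the first layer, this follows by integrating the vertices of~$\Lambda$ over $p=1$ and $p=-b$.
Otherwise, let $r$ be its maximal depth in the second layer, and take $p$ with $\omega(p)=r$ and $p\Delta\geq0$.
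In both layers, evaluate the velocity on the upper or the lower end of the chord of~$K$ over~$p$, according to the sign of its $r$-component.
This shows that the length is at least
\[
p\Delta+\tau w(p)+r=p\Delta+W(p).
\]
The right-hand side is a convex combination of $\tau$ and $\max\{\Delta,-b\Delta\}$, which proves the claim.

The increment of~$T$ between the endpoints is at most~\eqref{eq:path}.
Define $H(x)$ as the infimum of $T(y)$ plus the length of a path from $y\in Y'$ to~$x$.
Then $H$ is Lipschitz, $dH\in K$, and $H=T$ on~$Y'$.
Paths in the last circle have length zero, so $H$ is constant there and extends to the cone.

\medskip

By Lemma~\ref{lem:extension}, the given system has a filling of volume at most
\begin{equation} \label{eq:total}
2(1-b)+b(1+b)(2-\ell)+k\,\frac{b\ell^2}2=2+b^2(2-\ell).
\end{equation}
We now improve this bound in the first layer, which has multiplicity~$k$.
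Cover at least half of this layer by finitely many disjoint homothetic copies of~$D$.
On each copy, the functions $(f_i-\zeta)/(1+b)$ have their differentials in~$\Lambda_0$.
They are thus $1$-Lipschitz for the norm $\max_jg_j$ of~$\R^6$, and extend to~$\R^6$ with the same property.
Extend~$\zeta$ linearly, and replace $k$ times each copy of~$D$ by the corresponding copy of~$S$, attached along its boundary.
Translations do not change the area of a convex hull.
By Proposition~\ref{prop:BI}, the bound~\eqref{eq:total} therefore decreases by at least
\[
\frac k{35}\cdot\frac{\ell\tau}2\,|\Lambda|\geq\frac{b\ell}{70}\,|\Lambda_0|.
\]
Since $\ell$ and~$\Lambda_0$ do not depend on~$b$, this exceeds $b^2(2-\ell)$ for small~$b$.
\end{proof}

\begin{corollary} \label{coro:three}
There are compressible bodies in every dimension $n\geq3$.
\end{corollary}

\begin{proof}
Consider the wall system on~$\R^2$ given by $N$ pairwise independent integral linear forms~$a$, with weights~$1/N$.
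By~\eqref{eq:zonotope}, a large square~$Q_0$ centered at the origin has volume $2(1-1/N)$.
The measure $\frac1N\sum_a|d(\varphi\circ a)|$ on~$\partial Q_0$ has mass~$2$.
It defines a monotone piecewise linear map $\partial Q_0\to\R/2\Z$ of degree one, through which the system factors as a system of $1$-Lipschitz functions.
The mapping cylinder has volume zero, so $\partial Q_0$ has a filling of volume at most~$v$.
For large~$N$, this is less than~$\vol(Q_0)$.
Lemmas~\ref{lem:periodic} and~\ref{lem:product}.\eqref{p1} give a compressible body in dimension three.
Products with intervals give the higher dimensions.
\end{proof}

\section{Proof of the theorem in higher dimension} \label{sec:proof}

We first localize the definition of compressibility.

\begin{lemma} \label{lem:local}
Let $K$ be a compressible body and let $\Omega\subseteq\R^n$ be a bounded convex open set.
There is a system $f_i=p_i+u_i$, with $p_i$ linear and $u_i$ smooth and compactly supported in~$\Omega$, such that $K$ lies in the interior of $\conv\{p_i\}$ and $\vol_f(\Omega)<|\Omega|\,|K|$.
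\end{lemma}

\begin{proof}
Start from a periodic system $p_i+u_i$ as in the definition, multiplied by a constant slightly larger than~$1$.
Replace $u_i(x)$ by $\psi(x)\,u_i(jx)/j$, where $\psi$ is a cutoff function in~$\Omega$ equal to~$1$ outside a set of small measure.
For large~$j$, the differentials are bounded independently of~$\psi$, and the volume is close to $|\Omega|$ times the mean volume.
Mollifying changes the volume arbitrarily little, by dominated convergence.
\end{proof}

Let $\mathcal K$ be the space of convex bodies in~$(\R^n)^*$ with smooth positively curved boundary, endowed with the $C^2$ topology on their gauge functions restricted to the unit sphere.
These gauge functions form a convex set, so $\mathcal K$ is connected.

\begin{proposition} \label{prop:all}
If some convex body in dimension~$n$ is compressible, then every body of~$\mathcal K$ is compressible.
\end{proposition}

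\begin{proof}
Let $K,K'\in\mathcal K$, and suppose that their boundaries coincide near the set of points where a given direction is tangent to~$\partial K$.
We claim that $K$ is compressible if $K'$ is.

We may assume that the direction is~$dx_1$.
The two bodies have the same projection along~$dx_1$.
Over this projection, their chords are intervals $[\alpha,\beta]$ and $[\alpha',\beta']$, where $\alpha'-\alpha$ and $\beta'-\beta$ are smooth and compactly supported in the interior.
By positive curvature, for small $\varepsilon>0$ there is a convex set~$K''$ with the same projection whose chords $[\alpha'',\beta'']$ satisfy
\[
\alpha=\varepsilon\alpha'+(1-\varepsilon)\alpha'',\qquad\beta=\varepsilon\beta'+(1-\varepsilon)\beta''.
\]
Then $|K|=\varepsilon|K'|+(1-\varepsilon)|K''|$.
Every $p\in K$ can be written as $\varepsilon p'+(1-\varepsilon)p''$, with $p'\in K'$, $p''\in K''$ and $p'-p''\in\R\,dx_1$.

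Let $(q_i+u_i)$ be given by Lemma~\ref{lem:local} for~$K'$ and $\Omega=(0,\varepsilon)\times(0,1)^{n-1}$, and extend the~$u_i$ to $\Z^n$-periodic functions.
Write $p'=\sum\lambda_iq_i$ as a convex combination.
Let $f_p$ be the sum of $\sum\lambda_iu_i$ and of a piecewise linear function with differential~$p'$ where $x_1\in(0,\varepsilon)+\Z$ and differential~$p''$ elsewhere.
Then $f_p-p$ is periodic.
On~$\Omega$, the differential of~$f_p$ lies in $\conv\{q_i+du_i\}$, and on the rest of the unit cube it lies in~$K''$.
Hence there is $\eta>0$ such that every finite family of functions~$f_p$ has mean volume at most $|K|-\eta$.
Take a sufficiently dense finite set of points $p\in K$, and multiply the system by a constant slightly larger than~$1$.
This proves the claim.

Now fix $K\in\mathcal K$.
Choose a finite, even, smooth partition of unity~$(\psi_j)$ on the sphere of directions, so fine that $\partial K$ is transverse to a fixed direction over the support of each~$\psi_j$.
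Let $K'\in\mathcal K$ be close to~$K$, and let $h$ and~$h'$ be the two gauge functions.
The functions $h+(\psi_1+\dots+\psi_j)(h'-h)$ define a finite sequence of bodies of~$\mathcal K$ from~$K$ to~$K'$.
The claim applies to consecutive bodies, in both directions.
Thus compressibility is locally constant on~$\mathcal K$, hence constant.
Finally, some body of~$\mathcal K$ is compressible, since $\mathcal K$ is dense and compressibility is open for the Hausdorff distance.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:high}]
Take a chart centered at a point of~$U$, and let $K$ be the unit co-ball of~$F_0$ at this point.
By Corollary~\ref{coro:three} and Proposition~\ref{prop:all}, the body~$K$ is compressible.
If $F_0$ is reversible and $n$ is large, it is symmetrically compressible by Propositions~\ref{prop:symmetric} and~\ref{prop:all}.
Let $f_i=p_i+u_i$ be given by Lemma~\ref{lem:local} for the unit ball~$\Omega$.

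In the general case, write $0=\sum\lambda_ip_i$ as a convex combination and subtract $\sum\lambda_iu_i$ from all the functions.
This preserves the volume and ensures that $\conv\{df_i(x)\}$ contains the origin for every~$x$.
In the symmetric case, this holds already.
Thus
\[
G(x,v)=\max_idf_i(x)(v)
\]
is continuous, nonnegative and convex in~$v$.
Outside~$\Omega$, it equals $N(v)=\max_ip_i(v)$.
Mollify~$G$ in~$x$, average it over linear maps of~$v$ close to the identity, and add a small multiple of the Euclidean norm.
We obtain a Finsler metric $G'\geq G$, reversible in the symmetric case, with $\epsilon_n\vol(\Omega,G')<|\Omega|\,|K|$.
Every curve joining two points $x,y\in\partial\Omega$ has $G'$-length at least
\begin{equation} \label{eq:calibration}
\max_i\left(f_i(y)-f_i(x)\right)=N(y-x).
\end{equation}

Set $G'_r(x,v)=G'(x/r,v)$.
For small~$r$, the ball~$2r\Omega$ lies in~$U$, we have $F_0\leq N$ on this ball, and $\vol(r\Omega,G'_r)<\vol(r\Omega,F_0)$.
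Define
\[
F=\psi\,G'_r+(1-\psi)\,F_0,
\]
where the cutoff function~$\psi$ equals~$1$ on~$r\Omega$ and is supported in a slightly larger ball.
This is a Finsler metric, reversible in the symmetric case.
It satisfies $F\geq F_0$ outside~$r\Omega$, and $\vol(F)<\vol(F_0)$ if the larger ball is close enough to~$r\Omega$.

Consider a noncontractible loop transverse to $\partial(r\Omega)$.
Replace each of its arcs in~$r\Omega$ by the straight segment with the same endpoints.
By~\eqref{eq:calibration}, this gives a homotopic loop whose $F_0$-length is at most the $F$-length of the original one.
Hence $\MLS_{F_0}\leq\MLS_F$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coro:busemann}]
Apply the symmetric version of Lemma~\ref{lem:local} with $\Omega$ a ball.
The map $(f_i)$ from~$\overline\Omega$ to a finite-dimensional $\ell^\infty$ space agrees on~$\partial\Omega$ with the linear embedding~$(p_i)$, and it has smaller Holmes--Thompson volume.
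\end{proof}

\section{Open question} \label{sec:open}

For metrics which are not assumed reversible, the volume inequality holds on surfaces of negative Euler characteristic and fails in every higher dimension.
For reversible metrics, finitely many dimensions remain undecided.

\begin{question}
Does Theorem~\ref{theo:high} hold with $n_0=3$?
\end{question}

By Section~\ref{sec:proof}, it would be enough to find one symmetrically compressible body in dimension three.
The construction of Section~\ref{sec:walls} does not provide one, since it relies on concentration of measure to make the set $\{e>0\}$ negligible.
A symmetric version of Proposition~\ref{prop:circle} would provide one.
It would also disprove the reversible Finsler form of Gromov's filling area conjecture, which is studied in~\cite{Cos}.

\end{document}
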